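\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PF}{\mathrm{PF}}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

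\title[Monomial semigroups and $L^p$ group algebras]{Monomial semigroups and the isomorphism problem for $L^p$ group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{43A20, 47L10 (primary), 43A15, 46L10 (secondary)}
\keywords{Group algebra, convolution operator, isomorphism problem, Cartan semigroup}

\begin{abstract}
We prove that, for $p\neq2$, a countable ICC group is determined by its $p$-pseudofunctions, $p$-pseudomeasures or $p$-convolvers, regarded merely as a complex algebra. In particular, it is determined by its $\ell^1$-algebra. The reason is that every isomorphism of these algebras, isometric or not and twisted or not, preserves the \emph{monomial semigroup} up to conjugacy.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A discrete group $\Gamma$ gives rise to three standard Banach algebras of convolution operators on $\ell^p(\Gamma)$, the pseudofunctions $\PF_p(\Gamma)$, the pseudomeasures $\PM_p(\Gamma)$ and the convolvers $\CV_p(\Gamma)$. For $p=1$ they all equal $\ell^1(\Gamma)$, while for $p=2$ they yield the reduced C*-algebra and the von Neumann algebra of $\Gamma$. The isomorphism problem asks whether such an algebra remembers $\Gamma$. For $p=2$ it often does not, e.g.\ all countably infinite amenable groups with infinite conjugacy classes (ICC) have the same von Neumann algebra \cite{Connes}. For $p\neq2$ it always does, provided the norm is remembered as well. This is due to Wendel \cite{Wendel} for $p=1$ and to Gardella and Thiel \cite{GT} in general, and it has since been extended to twisted groups and to large classes of groupoids in \cite{CGT,HO,GG}. All these results concern isometric or contractive maps.

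What if the isomorphism is arbitrary? For $p=1$, Cohen \cite{Cohen} gave a complete answer for abelian groups, and Kalton and Wood \cite{KW} dealt with isomorphisms of norm close to $1$. Some hypothesis on the groups is certainly needed, as $\Gamma\times\Z_4$ and $\Gamma\times\Z_2^2$ always have isomorphic algebras. Just as for $p=2$, the natural class to consider is that of ICC groups, which are precisely those whose algebras have trivial centre. To our knowledge the problem has remained open for this class, for every $p\neq2$. It includes the $L^p$ versions of Connes' rigidity question and of the free group factor problem, which asks here whether $\PM_p(\F_2)$ and $\PM_p(\F_3)$ are isomorphic.

We solve this problem, phrasing the answer in the language of Bice, Clark, Lin and McCormick \cite{BCLM}. They showed that a twisted \'etale groupoid with isotropy should be recovered from its \emph{monomial semigroup}, the functions supported on bisections, rather than from its diagonal. A group is the extreme case, where the diagonal is just $\C$ and the monomials are the multiples of the point masses $\lambda_g$. In \cite{BCLM} the semigroup has to be supplied as extra data, since a C*-algebra can contain many such \emph{Cartan semigroups}. We show that, when $p\neq2$, the algebra already determines it up to conjugacy.

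\begin{thm}[Corollary \ref{cor:main}]\label{thm:main}
Let $p,q\in[1,\infty)\setminus\{2\}$. Let $\Gamma$ and $\Lambda$ be countable groups, at least one of which is ICC, with $\T$-valued $2$-cocycles $\sigma$ and $\omega$. Let $\Phi$ be an isomorphism of complex algebras
\[\PF_p(\Gamma,\sigma)\to\PF_q(\Lambda,\omega),\quad\PM_p(\Gamma,\sigma)\to\PM_q(\Lambda,\omega)\quad\text{or}\quad\CV_p(\Gamma,\sigma)\to\CV_q(\Lambda,\omega).\]
Then there are a group isomorphism $\theta:\Gamma\to\Lambda$, a function $\chi:\Gamma\to\T$ and an invertible $x\in\CV_q(\Lambda,\omega)$ such that, for all $g\in\Gamma$,
\[\Phi(\lambda_g)=\chi(g)\,x\lambda_{\theta(g)}x^{-1}.\]
In particular, $\Gamma\cong\Lambda$ and $\sigma$ is cohomologous to $\omega\circ(\theta\times\theta)$.
\end{thm}

So the algebras $\PM_p(\F_n)$ are pairwise non-isomorphic, and the $L^p$ version of Connes' rigidity holds for all ICC groups, with or without property (T). For $p=1$ we also describe all bounded homomorphisms into $\ell^1(\Lambda)$ with dense range when $\Lambda$ is ICC, and we show that the $\ell^1$-algebra of an arbitrary countable group determines its largest ICC quotient.

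The proof moves the monomials of $\Gamma$ into the von Neumann algebra of $\Lambda$. There they can be unitarised by an unbounded operator, extending a theorem of Vasilescu and Zsid\'o \cite{VZ}. Because $p\neq2$, the resulting unitaries have positive \emph{height}, a notion used by Ioana, Popa and Vaes \cite[\S3]{IPV} to conjugate one group basis of a II$_1$ factor onto another. Krogager and Vaes \cite[\S4]{KV} extended their criterion to groups of unitaries that are weakly mixing and also do not intertwine into any centraliser. Our groups are not known in advance to be group bases, and we can verify only one of these two conditions at a time. We therefore prove a criterion that needs only one, Theorem \ref{thm:unitary}. Its proof combines an averaging device from \cite{IPV} with a concentration compactness argument in the manner of \cite{BL,Lions}.

Section \ref{sec:prelim} fixes notation and shows that isomorphisms are automatically bounded. In Section \ref{sec:bounded} we unitarise bounded groups and estimate their height. Section \ref{sec:compact} produces a vector whose orbit is compact modulo monomials, and Section \ref{sec:monomial} shows that it conjugates the group into the monomial semigroup. Theorem \ref{thm:main} is proved in Section \ref{sec:iso}, and the last section contains the further results on $\ell^1$-algebras.

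\section{Preliminaries}\label{sec:prelim}

\subsection{Twists and Monomials}

Throughout, $\Gamma$ and $\Lambda$ are countable discrete groups with normalised $\T$-valued $2$-cocycles $\sigma$ and $\omega$. The \emph{convolution} of $a,b\in\ell^2(\Lambda)$ is
\[ab(h):=\sum_{k\in\Lambda}a(k)b(k^{-1}h)\omega(k,k^{-1}h).\]
The point masses $\lambda_h$ thus satisfy $\lambda_h\lambda_k=\omega(h,k)\lambda_{hk}$, and $\lambda_e=1$. The \emph{monomial semigroup} is $\bigcup_{h\in\Lambda}\C\lambda_h$, and the monomials of norm $1$ form the \emph{twist}
\[\Sigma=\Sigma_\Lambda:=\bigcup_{h\in\Lambda}\T\lambda_h,\]
a central extension of $\Lambda$ by $\T$. This is the construction of \cite{BCLM} for a groupoid with a single unit. We define $\Sigma_\Gamma$ from $\sigma$ in the same way. A homomorphism $\Theta:\Sigma_\Gamma\to\Sigma_\Lambda$ that fixes $\T$ pointwise has the form $\Theta(\lambda_g)=\chi(g)\lambda_{\theta(g)}$, where $\theta:\Gamma\to\Lambda$ is a homomorphism and the coboundary of $\chi$ is the ratio of $\sigma$ and $\omega\circ(\theta\times\theta)$. It is injective or surjective exactly when $\theta$ is.

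\begin{lemma}\label{lem:icc}
Assume $\Lambda$ is ICC.
\begin{enumerate}
\item Every finite dimensional subspace of $\ell^2(\Lambda)$ that is invariant under conjugation by $\Sigma$ is contained in $\C1$.
\item If $\Theta:\Sigma\to\Sigma$ is a homomorphism fixing $\T$ pointwise and $z\in\ell^2(\Lambda)$ satisfies $nz=z\Theta(n)$, for all $n\in\Sigma$, then $z$ is a monomial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $P$ is the projection onto the subspace then $h\mapsto\|P\lambda_h\|^2$ is summable and constant on conjugacy classes, so it vanishes off $e$.

(2) The modulus of $z$ is invariant under the action $h\cdot k=hk\theta(h)^{-1}$, so every point in the support of $z$ has a stabiliser of finite index. If $h$ fixes both $k$ and $l$ then $k^{-1}hk=\theta(h)=l^{-1}hl$, so $h$ commutes with $lk^{-1}$. For $k$ and $l$ in the support of $z$, the conjugacy class of $lk^{-1}$ is therefore finite and hence $k=l$.
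\end{proof}

\subsection{Affiliated Operators}

Let $M$ be the von Neumann algebra generated by $\Sigma$ acting on $\ell^2(\Lambda)$ by left convolution, and let $\tau$ be its canonical trace. We write $\Aff(M)$ for the *-algebra of affiliated operators with the measure topology, and $L^s\subseteq\Aff(M)$ for the noncommutative $L^s$-space of $(M,\tau)$ with norm $\|\cdot\|_s$.

Each $x\in L^1$ is determined by its coefficients $x(h):=\tau(x\lambda_h^*)$, which form an element of $c_0(\Lambda)$. This identifies $L^2$ with $\ell^2(\Lambda)$, and the product of two elements of $L^2$ with their convolution. To keep the two families of norms apart, we write $|x|_r$ for the $\ell^r$-norm of the coefficients. So $|x|_2=\|x\|_2$ and, for finitely supported $a$ and $b$,
\begin{equation}\label{eq:norms}
|x|_\infty\leq\|x\|_1,\qquad\|xy\|_1\leq\|x\|_2\|y\|_2\qquad\text{and}\qquad|axb|_\infty\leq|a|_1|x|_\infty|b|_1.
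\end{equation}
Interpolating between $\|x\|\leq|x|_1$ and $\|x\|_2=|x|_2$ gives the Hausdorff-Young inequality
\begin{equation}\label{eq:HY}
\|x\|_{r'}\leq|x|_r\qquad(1<r<2,\ \tfrac1r+\tfrac1{r'}=1).
\end{equation}
We will use the following standard facts, for which see \cite{Nelson,FK}.
\begin{enumerate}
\item[(M1)] $\Aff(M)$ is a complete metrisable topological *-algebra in which $M$ is dense. The closure of a von Neumann subalgebra $M_0\subseteq M$ meets $M$ in $M_0$.
\item[(M2)] The inclusion $L^1\subseteq\Aff(M)$ is continuous. If $x_n\to0$ in measure and $(y_n)$ and $(z_n)$ are bounded in $L^1$ then $y_nx_nz_n\to0$ in measure.
\item[(M3)] If a sequence converges in measure and is bounded in $L^s$, for some $s>1$, then it converges in $L^1$.
\end{enumerate}
We also need the mean ergodic theorem in the following form. For any group of unitaries on a separable Hilbert space, the projection onto the fixed vectors is the strong limit of a sequence of convex combinations of group elements.

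\subsection{Convolution Algebras}

Only two properties of the algebras in Theorem \ref{thm:main} will matter at first.

\begin{definition}
A Banach algebra $B$ of functions on $\Lambda$ under convolution is \emph{subquadratic} if
\begin{enumerate}
\item $\Sigma$ is a bounded subset of $B$, and
\item $B\subseteq\ell^r(\Lambda)$, with bounded inclusion, for some $r<2$.
\end{enumerate}
Let $\overline B$ denote the set of pointwise limits of bounded sequences in $B$. We call $B$ \emph{saturated} if $\overline B=B$, and \emph{monomially generated} if $\Sigma$ has dense span in $B$.
\end{definition}

Note that any subquadratic $B$ is a unital subalgebra of $\Aff(M)$.

\begin{example}\label{ex:algebras}
For $1<p<\infty$, the algebra $\CV_p(\Lambda,\omega)$ consists of the functions $a$ whose left convolution operator is bounded on $\ell^p(\Lambda)$, with the operator norm. The norm closure and weak* closure of the span of $\Sigma$ are $\PF_p(\Lambda,\omega)$ and $\PM_p(\Lambda,\omega)$ respectively. For $p=1$, all three denote the twisted $\ell^1$-algebra.

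Up to phases, each row and each column of the matrix of $a$ is a rearrangement of $a$. So both $|a|_p$ and $|a|_{p'}$ are at most the operator norm, and all three algebras are subquadratic when $p\neq2$, with $r=\min(p,p')$. By definition, $\PF_p$ is monomially generated. On bounded sets, pointwise convergence is weak* convergence, so $\PM_p$ and $\CV_p$ are saturated.
\end{example}

\begin{prop}\label{prop:continuity}
Every subquadratic $B$ is semisimple. Hence every algebra isomorphism from a Banach algebra onto $B$ is bounded.
\end{prop}

\begin{proof}
We claim that $\tau(b)=0$ for every quasinilpotent $b\in B$. The Fuglede-Kadison determinant $\det(x)=\exp\tau(\log|x|)$ is multiplicative on operators with $\tau(\log^+|x|)<\infty$, by \cite[\S2]{HS}, and $\det(x)\leq\|x\|_2$ by Jensen's inequality. Thus $f(z):=\log\det(e^{zb})$ is an additive real valued function on $\C$ and
\[f(z)=nf(z/n)\leq n\log\|e^{zb/n}\|_2\to\operatorname{Re}(z\tau(b)).\]
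Applying this also to $-z$ yields $f(z)=\operatorname{Re}(z\tau(b))$. As $b$ is quasinilpotent, for each $\varepsilon>0$ there is a constant $C_\varepsilon$ with $f(z)\leq\log\|e^{zb}\|_2\leq\varepsilon|z|+C_\varepsilon$, which proves the claim.

If $b$ is in the radical then each $b\lambda_h^*$ is quasinilpotent, so $b(h)=0$ for all $h$. The last statement is Johnson's theorem \cite{Johnson} that homomorphisms from Banach algebras onto semisimple Banach algebras are continuous.
\end{proof}

\section{Bounded Groups}\label{sec:bounded}

An isomorphism carries the twist of $\Gamma$ onto a bounded group of invertible elements. Here we turn such a group into a group of unitaries. In this section we assume that
\begin{center}
\textbf{$B$ is subquadratic and $\U$ is a bounded subgroup of $B^\times$.}
\end{center}
Fix $r\in(1,2)$ and $K$ with $|u|_r\leq K$, and hence $\|u\|_2\leq K$, for all $u\in\U$. The elements of $\U$ need not act boundedly on $\ell^2(\Lambda)$, so the unitarising operator must be allowed to be unbounded too.

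\begin{prop}\label{prop:unitarise}
There is a positive invertible $v\in\Aff(M)$ such that $v,v^{-1}\in L^2$ and $\G:=v\,\U v^{-1}$ consists of unitaries of $M$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the closed convex hull of $\{u^*u:u\in\U\}$ in $L^1$. By \eqref{eq:HY}, $\mathcal C$ is bounded in the reflexive space $L^{r'/2}$, so it is weakly compact in $L^1$.

For $u\in\U$, the affine map $y\mapsto u^*yu$ preserves the convex hull and is continuous in measure. By (M2) and (M3), it maps $\mathcal C$ norm continuously into itself. It is then weakly continuous on $\mathcal C$ as well, since preimages of closed half-spaces are closed and convex. Moreover, if $y,z\in\mathcal C$ and $u_n^*(y-z)u_n\to0$ in $L^1$ then $y=z$, by (M2), because $(u_n^{-1})$ is bounded in $L^2$. So these maps form a non-contracting group of weakly continuous affine maps of a weakly compact convex set. The Ryll-Nardzewski theorem \cite{NA} yields $\alpha\in\mathcal C$ with $u^*\alpha u=\alpha$, for all $u\in\U$.

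For $y\in M$ and $u\in\U$ we have $|\tau(y)|=|\tau(u^{-1}uy)|\leq K\|uy\|_2$. Passing to $\mathcal C$ gives $|\tau(y)|^2\leq K^2\tau(y^*\alpha y)$. For $y=(\alpha+\varepsilon)^{-1}$ we also have $\tau(y^*\alpha y)\leq\tau(y)$, so $\tau((\alpha+\varepsilon)^{-1})\leq K^2$. Letting $\varepsilon\to0$ shows that $\alpha$ is invertible with $\alpha^{-1}\in L^1$.

Thus $v:=\alpha^{1/2}$ and its inverse lie in $L^2$. Each $w=vuv^{-1}$ satisfies $w^*w=v^{-1}u^*\alpha uv^{-1}=1$, so $w$ is a unitary of the finite von Neumann algebra $M$.
\end{proof}

Following \cite{IPV}, we say that a group $\G$ of unitaries of $M$ has \emph{positive height} if
\[\inf_{w\in\G}|w|_\infty>0.\]
The next result is the point at which $p\neq2$ is indispensable.

\begin{prop}\label{prop:height}
The group $\G=v\,\U v^{-1}$ has positive height.
\end{prop}

\begin{proof}
For $u\in\U$, we have $1=\tau(uu^{-1})\leq K|u|_2$ and $|u|_2^2\leq|u|_\infty^{2-r}K^r$. As $r<2$, there is $c>0$ with $|u|_\infty\geq c$, for all $u\in\U$. Take finitely supported $a$ and $b$ with
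\[\|v^{-1}-a\|_2\|v\|_2+\|a\|_2\|v-b\|_2\leq c/2.\]
If $w=vuv^{-1}$ then \eqref{eq:norms} yields $|u-awb|_\infty\leq\|v^{-1}wv-awb\|_1\leq c/2$ and hence
\[c/2\leq|awb|_\infty\leq|a|_1|b|_1|w|_\infty.\qedhere\]
\end{proof}

\section{Compact Vectors}\label{sec:compact}

In this section we forget about $B$ and assume only that
\begin{center}
\textbf{$\G$ is a group of unitaries of $M$ with positive height.}
\end{center}
We look for a unitary conjugating $\G$ into $\Sigma$ among the unit vectors $\xi\in L^2$ whose translates $w\xi$ are, on average, as concentrated as possible. Concentration will be measured by the $\ell^4$-norm. The required average comes from the tensor identity used in \cite[\S3]{IPV}.

\begin{lemma}\label{lem:mean}
There are finitely supported probability measures $\mu_k$ on $\G$ such that
\[m_k(\xi):=\sum_{w\in\G}\mu_k(w)|w\xi|_4^4\]
converges to a limit $m(\xi)$, for every $\xi\in L^2$. On each orbit $\G\xi\Sigma$, the function $m$ is constant and the convergence is uniform.
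\end{lemma}

\begin{proof}
Let $L\Lambda$ be the untwisted group von Neumann algebra, with canonical unitaries $l_h$. The formulas $\Delta_1(\lambda_h)=\lambda_h\otimes l_h$ and $\Delta_2(\lambda_h)=l_h\otimes\lambda_h$ define trace preserving embeddings of $M$, which extend isometrically to $L^2$. Put
\[\pi_1(\xi):=\Delta_1(\xi)\otimes\xi\qquad\text{and}\qquad\pi_2(\xi):=\xi\otimes\Delta_2(\xi).\]
These lie in the $L^2$-space of $M\mathbin{\overline\otimes}L\Lambda\mathbin{\overline\otimes}M$, whose trace we also denote by $\tau$. Each $\pi_i$ respects products with elements of $M$ and takes unitaries to unitaries, and $\pi_1=\pi_2$ on $\Sigma$. Comparing coefficients gives $\langle\pi_1(\xi),\pi_2(\xi)\rangle=|\xi|_4^4$. Setting $Y_\xi:=\pi_1(\xi)\pi_2(\xi)^*$, which is integrable, we obtain, for all $w\in\G$ and $n\in\Sigma$,
\[|w\xi|_4^4=\tau(\pi_2(w)^*\pi_1(w)Y_\xi)\qquad\text{and}\qquad Y_{w\xi n}=\pi_1(w)Y_\xi\pi_2(w)^*.\]

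Let $X$ be the unique element of minimal $2$-norm in the $\|\cdot\|_2$-closed convex hull of $\{\pi_2(w)^*\pi_1(w):w\in\G\}$. Then $\|X\|\leq1$ and, by uniqueness, $\pi_2(w)^*X\pi_1(w)=X$ for all $w\in\G$. So $m(\xi):=\tau(XY_\xi)$ is constant on orbits. Choose $\mu_k$ such that $X_k:=\sum_w\mu_k(w)\pi_2(w)^*\pi_1(w)$ converges to $X$ in $2$-norm. For any $\zeta\in\G\xi\Sigma$ and any square integrable $Y$,
\[|m_k(\zeta)-m(\zeta)|=|\tau((X_k-X)Y_\zeta)|\leq2\|Y_\xi-Y\|_1+\|X_k-X\|_2\|Y\|_2.\]
As $Y$ can be taken arbitrarily close to $Y_\xi$ in $1$-norm, the convergence is uniform.
\end{proof}

The function $m$ is non-negative and homogeneous of degree $4$. Also $m(1)>0$, because $\G$ has positive height. Thus
\[s:=\sup\{m(\xi):\|\xi\|_2=1\}\in(0,1].\]
Next we show that almost maximal vectors cannot split. This is an averaged form of the Brezis-Lieb lemma \cite{BL}.

\begin{lemma}\label{lem:split}
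If $(\xi_j)$ are unit vectors with $m(\xi_j)\to s$ and $\xi_j\to\xi\neq0$ weakly, then $\xi_j\to\xi$ in norm and $m(\xi)=s$.
\end{lemma}

\begin{proof}
Let $D_w$ be the diagonal operator on $\ell^2(\Lambda)$ with entries $|(w\xi)(h)|^2$. The positive operators $T_k:=\sum_w\mu_k(w)w^*D_ww$ all have trace $\|\xi\|_2^2$. A subsequence converges weakly to a positive operator $T$ of finite trace, which is thus compact.

For $a,b\in\C$ we have $\big||a+b|^4-|a|^4-|b|^4\big|\leq7|a||b|(|a|^2+|b|^2)$. Apply this to the coefficients of $w\xi$ and $w\eta$, sum, average with respect to $\mu_k$ and use the Cauchy-Schwarz inequality. In the limit we obtain, for all $\eta\in L^2$,
\[|m(\xi+\eta)-m(\xi)-m(\eta)|\leq7\langle T\eta,\eta\rangle^{1/2}(\|\xi\|_2^2+\|\eta\|_2^2).\]
For $\eta=\xi_j-\xi$ the right hand side tends to $0$, as $T$ is compact. With $t=\|\xi\|_2^2$ we have $\|\xi_j-\xi\|_2^2\to1-t$ and hence
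\[s=m(\xi)+\lim_jm(\xi_j-\xi)\leq st^2+s(1-t)^2.\]
As $0<t\leq1$ and $s>0$, this forces $t=1$, and both conclusions follow.
\end{proof}

\begin{prop}\label{prop:compact}
There are a unit vector $\xi\in L^2$ and a norm compact set $\K\subseteq L^2$ of unit vectors such that
\[\G\xi\subseteq\K\Sigma.\]
\end{prop}

\begin{proof}
Take unit vectors $\xi_j$ with $s/2<m(\xi_j)\to s$. Since $|\zeta|_4^4\leq|\zeta|_\infty^2$ for unit vectors $\zeta$, we may replace $\xi_j$ by another point of $\G\xi_j\Sigma$ to ensure that $|\xi_j(e)|^2\geq s/2$. A subsequence then has a non-zero weak limit $\xi$. By Lemma \ref{lem:split}, $\xi$ is a unit vector with $m(\xi)=s$.

We claim that $|\zeta|_\infty$ is bounded below on $\mathcal O:=\G\xi\Sigma$. By Lemma \ref{lem:mean}, there is $k$ with $m_k\geq s/2$ on $\mathcal O$. Put $\delta=\sqrt{s/2}$ and, for each of the finitely many $w$ in the support of $\mu_k$, take a finitely supported $a_w$ with $\|w-a_w\|_2\leq\delta/2$. For each $\zeta\in\mathcal O$, one of these $w$ satisfies
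\[\delta\leq|w\zeta|_\infty\leq|a_w|_1|\zeta|_\infty+\delta/2,\]
by \eqref{eq:norms}. This proves the claim.

So there is $c>0$ such that $\mathcal O\subseteq\mathcal O_c\Sigma$, where $\mathcal O_c:=\{\zeta\in\mathcal O:|\zeta(e)|\geq c\}$. Every sequence in $\mathcal O_c$ has a subsequence with a non-zero weak limit, and this subsequence converges in norm by Lemma \ref{lem:split}. We can therefore take $\K$ to be the closure of $\mathcal O_c$.
\end{proof}

\section{The Monomial Semigroup}\label{sec:monomial}

We now show that the vector just constructed is the conjugating unitary. The following lemma is a special case of Popa's intertwining argument \cite[\S2]{Popa}.

\begin{lemma}\label{lem:index}
Let $\G$ be a group of unitaries generating $M$. Let $C\subseteq\Lambda$ be a subgroup, let $F\subseteq\Lambda$ be finite and let $P$ be the projection onto $\ell^2(FC)$. If $\inf_{w\in\G}\|Pw\xi\|_2>0$, for some $\xi\in L^2$, then $C$ has finite index.
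\end{lemma}

\begin{proof}
The commutant of the right multiplications by $\{\lambda_c:c\in C\}$ contains $M$ and $P$. It carries the faithful normal semifinite trace $\Tr(T)=\sum_h\langle T\lambda_h,\lambda_h\rangle$, where $h$ runs through representatives of $\Lambda/C$. Let $T$ be the unique element minimising $\Tr(T^2)$ in the weakly closed convex hull of $\{w^*Pw:w\in\G\}$. Then $T\geq0$, $\Tr(T)\leq|F|$ and $\langle T\xi,\xi\rangle>0$. By uniqueness, $T$ commutes with $\G$ and hence with $M$. So $\langle T\lambda_h,\lambda_h\rangle=\langle T\lambda_e,\lambda_e\rangle$ for all $h$, and this number is positive because $\lambda_e$ is cyclic for $M$ and $T\neq0$. As $\Tr(T)<\infty$, there are only finitely many cosets.
\end{proof}

Let us call a group $\G$ of unitaries of $M$ \emph{weakly mixing} if every finite dimensional subspace of $L^1$ that is invariant under conjugation by $\G$ is contained in $\C1$. In this case every $y\in L^1$ with relatively compact conjugation orbit is a scalar. Indeed, on the closed span of such an orbit, the strong closure of $\G$ is a compact group, so the finite dimensional invariant subspaces have dense span there by the Peter-Weyl theorem.

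\begin{thm}\label{thm:unitary}
Let $\G$ be a group of unitaries of $M$ with positive height. Assume that
\begin{enumerate}
\item[(a)] $\Lambda$ is ICC and $\G$ generates $M$, or
\item[(b)] $\G$ is weakly mixing.
\end{enumerate}
Then there is a unitary $\xi\in M$ with $\xi^*\G\xi\subseteq\Sigma$.
\end{thm}

\begin{proof}
Take $\xi$ and $\K$ from Proposition \ref{prop:compact}. We claim that, for every $w_0\in\G$, the element $y:=(w_0\xi)^*\xi\in L^1$ has at most one non-zero coefficient. The theorem follows from this claim. Indeed, $w_0=1$ gives $\xi^*\xi=1$, so $\xi$ is a unitary, and then each $\xi^*w_0^*\xi$ is a unitary monomial.

Suppose instead that $y(t_1)$ and $y(t_2)$ are non-zero, where $t:=t_1^{-1}t_2\neq e$. As $\K^*\K$ is compact in $L^1$, it is compact in $c_0(\Lambda)$. So outside some finite set $F_0$, all the coefficients of its elements are smaller in modulus than both $y(t_1)$ and $y(t_2)$. Given $w\in\G$, write
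\[w\xi=kn\qquad\text{and}\qquad ww_0\xi=k'n',\]
where $k,k'\in\K$, $n\in\T\lambda_h$ and $n'\in\T\lambda_{h'}$. Then $k'^*k=n'yn^*$, so $h't_1h^{-1}$ and $h't_2h^{-1}$ both lie in $F_0$. Consequently,
\begin{equation}\label{eq:conj}
hth^{-1}\in F_0^{-1}F_0.
\end{equation}

Assume (a), and let $C$ be the centraliser of $t$. By \eqref{eq:conj}, there is a finite set $F_1$, independent of $w$, with $h\in F_1C$. By compactness, there is a finite set $F_2$ such that the restriction of each $k\in\K$ to $F_2$ has $2$-norm at least $1/2$. So the restriction of each $w\xi$ to $F_2F_1C$ has $2$-norm at least $1/2$. By Lemma \ref{lem:index}, $C$ has finite index, contradicting the ICC condition.

Assume (b). The conjugates $w\xi\xi^*w^*=kk^*$ range over a relatively compact subset of $L^1$, so $\xi\xi^*=1$ and $\xi$ is a unitary. By \eqref{eq:conj}, the conjugates $w\xi\lambda_t\xi^*w^*=k(n\lambda_tn^*)k^*$ also range over a relatively compact set. So $\xi\lambda_t\xi^*$ is a scalar, contradicting $t\neq e$.
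\end{proof}

To apply this to bounded groups, we need to be able to check weak mixing inside $B$.

\begin{lemma}\label{lem:mixing}
Let $B$ be subquadratic and saturated, and let $\U$ be a bounded subgroup of $B^\times$. Assume that every finite dimensional subspace of $B$ that is invariant under conjugation by $\U$ is contained in $\C1$. Then $\G=v\,\U v^{-1}$ from Proposition \ref{prop:unitarise} is weakly mixing.
\end{lemma}

\begin{proof}
Take a finite dimensional invariant subspace of $L^1$. It has a basis $f_1,\ldots,f_d$ in which conjugation by $w\in\G$ is given by a unitary matrix $\rho(w)$. So $f:=\sum_jf_j\otimes e_j$ is fixed by the representation $\Pi(w):=\Ad w\otimes\overline{\rho(w)}$, which is unitary on $L^2\otimes\C^d$ and uniformly bounded on $L^1\otimes\C^d$. Take convex combinations $E_k$ of the $\Pi(w)$ as in the mean ergodic theorem. By density, they converge strongly on $L^1\otimes\C^d$ to a bounded operator $E$ whose values are fixed by $\Pi$, and $Ef=f$.

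Let $a$ be finitely supported and let $\eta\in\C^d$. Conjugating the components of $E_k(vav^{-1}\otimes\eta)$ by $v^{-1}$ gives a convex combination of the elements
\[uau^{-1}\otimes\overline{\rho(vuv^{-1})}\eta\qquad(u\in\U).\]
These combinations are bounded in $B\otimes\C^d$ and converge in measure. By (M3) they converge pointwise, so the components of the limit lie in $B$. These components span a finite dimensional subspace that is invariant under conjugation by $\U$, so they are scalars. Hence $E(vav^{-1}\otimes\eta)\in1\otimes\C^d$.

The elements $vav^{-1}$ are dense in $L^1$. Indeed, if $z\in M$ annihilates them then all coefficients of $v^{-1}zv\in L^1$ vanish, so $z=0$. Thus $f=Ef\in1\otimes\C^d$, i.e.\ each $f_j$ is a scalar.
\end{proof}

We can now prove that large bounded groups consist of monomials, up to conjugacy.

\begin{thm}\label{thm:bounded}
Let $B$ be subquadratic and let $\U$ be a bounded subgroup of $B^\times$. Assume that
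\begin{enumerate}
\item[(a)] $\Lambda$ is ICC and $\U$ has dense span in $\ell^2(\Lambda)$, or
\item[(b)] $B$ and $\U$ satisfy the hypotheses of Lemma \ref{lem:mixing}.
\end{enumerate}
Then there is an invertible $x\in\Aff(M)$ with $x,x^{-1}\in\overline B$ and $x^{-1}\U x\subseteq\Sigma$. In case \textup{(a)}, $x^{-1}\U x$ projects onto $\Lambda$. In case \textup{(b)}, $\Lambda$ is ICC.
\end{thm}

\begin{proof}
Let $\G=v\,\U v^{-1}$, which has positive height by Proposition \ref{prop:height}. In case (a), the span of $\U$ is dense in $\Aff(M)$, and hence so is the span of $\G$. Thus $\G$ generates $M$, by (M1). In case (b), $\G$ is weakly mixing, by Lemma \ref{lem:mixing}. Either way, Theorem \ref{thm:unitary} yields a unitary $\xi$ with $\xi^*\G\xi\subseteq\Sigma$. Put $x:=v^{-1}\xi$, so that $x,x^{-1}\in L^2$ and $n_u:=x^{-1}ux\in\Sigma$, for all $u\in\U$.

In case (a), the $n_u$ generate $M$, so their image cannot be a proper subgroup of $\Lambda$. In case (b), the $n_u$ form a weakly mixing group, and a finite conjugacy class of $\Lambda$ spans a subspace that is invariant under conjugation by them. So $\Lambda$ is ICC.

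In both cases, only the scalars in $L^2$ commute with all the $n_u$. For $a\in\Sigma$, the mean ergodic theorem thus yields convex combinations of the elements $n_u(x^{-1}a)n_u^{-1}$ converging in $L^2$ to $\tau(x^{-1}a)1$. Multiplying on the left by $x$ gives convex combinations of the elements $uan_u^{-1}$ that converge in $L^1$, and hence pointwise, to $\tau(x^{-1}a)x$. These are bounded in $B$. Choosing $a$ with $\tau(x^{-1}a)\neq0$ shows that $x\in\overline B$. The same argument applied to $n_uau^{-1}=n_u(ax)n_u^{-1}x^{-1}$ shows that $x^{-1}\in\overline B$.
\end{proof}

\section{The Isomorphism}\label{sec:iso}

It remains to see that an isomorphism conjugates one monomial semigroup \emph{onto} the other. The twist, and with it the group, can then be read off.

\begin{thm}\label{thm:iso}
Let $A$ and $B$ be subquadratic algebras over $(\Gamma,\sigma)$ and $(\Lambda,\omega)$ that are both monomially generated or both saturated. Assume that at least one of $\Gamma$ and $\Lambda$ is ICC. For every algebra isomorphism $\Phi:A\to B$, there are an isomorphism $\Theta:\Sigma_\Gamma\to\Sigma_\Lambda$ fixing $\T$ pointwise and an invertible $x\in\Aff(M)$ such that $x,x^{-1}\in\overline B$ and
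\[\Phi(n)=x\Theta(n)x^{-1}\qquad(n\in\Sigma_\Gamma).\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:continuity}, $\Phi$ and $\Phi^{-1}$ are bounded, so $\U:=\Phi(\Sigma_\Gamma)$ is a bounded subgroup of $B^\times$. Whenever Theorem \ref{thm:bounded} applies to $\U$, the formula $\Theta(n):=x^{-1}\Phi(n)x$ defines an injective homomorphism $\Sigma_\Gamma\to\Sigma_\Lambda$ fixing $\T$ pointwise.

First assume $A$ and $B$ are monomially generated. Then $\U$ has dense span in $B$ and hence in $\ell^2(\Lambda)$. If $\Lambda$ is ICC then Theorem \ref{thm:bounded}(a) applies and $\Theta$ is surjective, as required. If $\Gamma$ is ICC then the same argument for $\Phi^{-1}$ shows that $\Lambda\cong\Gamma$, so $\Lambda$ is ICC as well.

Now assume $A$ and $B$ are saturated. If $\Gamma$ is ICC then Theorem \ref{thm:bounded}(b) applies to $\U$, by Lemma \ref{lem:icc}(1) and the inclusion $A\subseteq\ell^2(\Gamma)$, and so $\Lambda$ is ICC. By symmetry, both groups are ICC whichever one we started with. We therefore obtain $x\in B^\times$ and $\Theta$ for $\Phi$, and also $y\in A^\times$ and $\Theta':\Sigma_\Lambda\to\Sigma_\Gamma$ for $\Phi^{-1}$. Setting $z:=\Phi(y)x\in B^\times$, we see that
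\[n=\Phi(y\Theta'(n)y^{-1})=z\,\Theta(\Theta'(n))\,z^{-1}\qquad(n\in\Sigma_\Lambda).\]
By Lemma \ref{lem:icc}(2), $z$ is a monomial. So $\Theta\circ\Theta'$ is surjective and hence so is $\Theta$.
\end{proof}

\begin{remark}
In the proof, $\C\,v\Phi(\Sigma_\Gamma)v^{-1}$ is a *-semigroup whose positive elements are scalars. The stability condition that \cite{BCLM} imposes on a Cartan semigroup here says that $\tau$ vanishes on its non-scalar elements. This is not clear in advance, as $\Phi$ is not assumed to preserve traces. Theorem \ref{thm:unitary} shows that it holds, so every isomorphism produces a Cartan semigroup, and that this semigroup is unitarily conjugate to the standard one.
\end{remark}

\begin{cor}\label{cor:main}
Theorem \ref{thm:main} holds. In particular, if $p\in[1,\infty)\setminus\{2\}$, $\Gamma$ is ICC and $\mathrm{X}$ is any one of $\PF$, $\PM$ and $\CV$, then
\[\mathrm{X}_p(\Gamma)\cong\mathrm{X}_p(\Lambda)\text{ as complex algebras}\qquad\Leftrightarrow\qquad\Gamma\cong\Lambda.\]
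\end{cor}

\begin{proof}
By Example \ref{ex:algebras}, Theorem \ref{thm:iso} applies in each case, and $\overline B\subseteq\CV_q(\Lambda,\omega)$. Now write $\Theta(\lambda_g)=\chi(g)\lambda_{\theta(g)}$.
\end{proof}

\begin{example}
The wreath products $\Z_4\wr\Z$ and $\Z_2^2\wr\Z$ are ICC and have different abelianisations. An isomorphism $\C[\Z_4]\cong\C[\Z_2^2]$ induces isomorphisms of their complex group rings, their C*-algebras and their von Neumann algebras. By Corollary \ref{cor:main}, their algebras are nevertheless non-isomorphic for every $p\neq2$.
\end{example}

\section{\texorpdfstring{$\ell^1$}{l1}-Algebras}

In this last section all cocycles are trivial. As $\ell^1(\Lambda)$ is both saturated and monomially generated, our results take a particularly simple form. The first is a non-abelian counterpart of Cohen's theorem \cite{Cohen}, in which $\Gamma$ is arbitrary.

\begin{cor}
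If $\Lambda$ is ICC then every bounded homomorphism $\Phi:\ell^1(\Gamma)\to\ell^1(\Lambda)$ with dense range is given by
\[\Phi(\lambda_g)=\chi(g)\,x\lambda_{\theta(g)}x^{-1},\]
for a character $\chi$ of $\Gamma$, an epimorphism $\theta:\Gamma\to\Lambda$ and an invertible $x\in\ell^1(\Lambda)$. Moreover,
\[\operatorname{Out}(\ell^1(\Lambda))\cong\operatorname{Hom}(\Lambda,\T)\rtimes\operatorname{Out}(\Lambda).\]
\end{cor}

\begin{proof}
As $\Phi$ has dense range, it is unital and Theorem \ref{thm:bounded}(a) applies to $\Phi(\Sigma_\Gamma)$. This proves the first statement. By Theorem \ref{thm:iso}, every automorphism of $\ell^1(\Lambda)$ is the product of an inner one and one of the form $\lambda_h\mapsto\chi(h)\lambda_{\theta(h)}$. By Lemma \ref{lem:icc}(2), the latter is inner only when $\chi$ is trivial and $\theta$ is inner.
\end{proof}

Finally, we can drop the ICC hypothesis at the cost of passing to a quotient. Let $\FC(\Gamma)$ be the normal subgroup of elements with finite conjugacy class. Repeatedly factoring out $\FC$, and taking unions of kernels at limit ordinals, we arrive at the largest ICC quotient $\Gamma_{\mathrm{icc}}$ of $\Gamma$, which may be trivial.

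\begin{thm}
For all countable groups $\Gamma$ and $\Lambda$,
\[\ell^1(\Gamma)\cong\ell^1(\Lambda)\text{ as complex algebras}\qquad\Rightarrow\qquad\Gamma_{\mathrm{icc}}\cong\Lambda_{\mathrm{icc}}.\]
\end{thm}

\begin{proof}
Let $\Phi$ be an isomorphism, necessarily bounded, and let $\epsilon$ denote the augmentation $a\mapsto\sum_ga(g)$. Then $\chi(g):=\epsilon(\Phi(\lambda_g))$ is a $\T$-valued character. Precomposing $\Phi$ with $\lambda_g\mapsto\overline{\chi(g)}\lambda_g$, we may assume that $\Phi$ preserves $\epsilon$.

Let $J\subseteq\ell^1(\Gamma)$ be the closed ideal generated by the central elements in the kernel of $\epsilon$. We claim that $J$ is the kernel of $\ell^1(\Gamma)\to\ell^1(\Gamma/\FC(\Gamma))$. Central elements are supported on $\FC(\Gamma)$, so $J$ is contained in this kernel. Conversely, if $g\in\FC(\Gamma)$ then the average of the conjugates of $\lambda_g$ equals $1$ modulo $J$. The unit of a unital Banach algebra is an extreme point of its unit ball \cite{BK}, so $\lambda_g-1\in J$. These elements generate the kernel, which proves the claim.

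Thus $\Phi$ induces an augmentation preserving isomorphism from $\ell^1(\Gamma/\FC(\Gamma))$ onto $\ell^1(\Lambda/\FC(\Lambda))$. We can iterate this transfinitely, because at a limit ordinal the kernel in the $\ell^1$-algebra is the closure of the union of the earlier kernels. So $\ell^1(\Gamma_{\mathrm{icc}})\cong\ell^1(\Lambda_{\mathrm{icc}})$, and Corollary \ref{cor:main} applies.
\end{proof}

The groups $\Gamma\times\Z_4$ and $\Gamma\times\Z_2^2$ show that the conclusion cannot in general be improved to $\Gamma\cong\Lambda$. We have not decided whether it can be for torsion-free groups that are not ICC.

\end{document}
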